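\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\def\var{\varepsilon}

\begin{document}

\title[Exponential relaxation without angular cutoff]
{Exponential relaxation and entropy production estimates for the
Boltzmann equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $H$ theorem for the spatially homogeneous Boltzmann equation
with long-range interactions, far from equilibrium. The collision kernel has
order $\gamma$ in the relative velocity and an angular singularity of order
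$\alpha\in(0,2)$. The distribution has finite entropy and a finite moment
$e^{a|v|^\beta}$, $0<\beta\le2$. For $-2<\gamma\le0$ we prove that relaxation
is exponential throughout this class if and only if
$\gamma+\alpha\beta/2\ge0$. When the inequality is strict, the rate is that of
the linearized spectral gap, up to an arbitrarily small loss. For Gaussian
tails the criterion is the spectral gap condition $\gamma+\alpha\ge0$ of Mouhot
and Strain. We also prove that Cercignani's linear inequality between entropy
and entropy production holds in this class if and only if
$\gamma+\alpha+\beta(1-\alpha/2)\ge2$, and we find its optimal replacement
otherwise. In particular, moderately soft potentials relax exponentially
although Cercignani's inequality fails for them even with Gaussian tails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mouhot and Strain~\cite{MS} discovered that grazing collisions create a
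spectral gap for the linearized Boltzmann operator, even for moderately soft
potentials. They closed their introduction with two questions on the nonlinear
operator. Can stretched exponential decay in velocity restore Cercignani's
conjecture for physical interactions? And why do the linearized and nonlinear
entropy productions behave so differently? We answer both for long-range
interactions, and we show that their spectral gap governs the relaxation of
large solutions.

\subsection{The Boltzmann equation}
We consider
\begin{equation}\label{eq:B}
\partial_tf=Q(f,f),\qquad
Q(g,f)=\int_{\R^3\times\Sp}B\,(g'_*f'-g_*f)\,dv_*\,d\sigma,\qquad v\in\R^3 .
\end{equation}
Here $f'=f(v')$, $g_*=g(v_*)$, $g'_*=g(v'_*)$, and
\[
z=v-v_*,\qquad v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma .
\]
Let $\theta$ be the angle between $z$ and $\sigma$. After the usual
symmetrization, $B$ vanishes for $\theta>\pi/2$. We assume
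\begin{equation}\label{eq:kernel}
B=|z|^\gamma\,b(\cos\theta),\qquad
b_0\,\theta^{-2-\alpha}\le b(\cos\theta)\le b_1\,\theta^{-2-\alpha}
\quad(0<\theta\le\pi/2),
\end{equation}
with $b_0>0$, $0<\alpha<2$ and $-3<\gamma<2-\alpha$. This includes every
repulsive potential $r^{-(s-1)}$ with $s>2$, for which $\gamma=(s-5)/(s-1)$
and $\alpha=2/(s-1)$.

For a test function $\varphi$, put
\[
\cA\varphi(v,v_*)=\int_{\Sp}B\,(\varphi'-\varphi)\,d\sigma,\qquad
\bar\cA\varphi(v,v_*)=\cA\varphi(v,v_*)+\cA\varphi(v_*,v),
\]
where the azimuthal integration is done first. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
\Big|\int_{\theta\le\theta_0}b\,(\varphi'-\varphi)\,d\sigma\Big|
\le C\theta_0^{2-\alpha}\big(|z|\,\|\nabla\varphi\|+|z|^2\|\nabla^2\varphi\|\big),\\
|\bar\cA\varphi|\le C|z|^{2+\gamma}\|\nabla^2\varphi\| ,
\end{gathered}
\end{equation}
with supremum norms on the ball of diameter $[v,v_*]$. For $\gamma>-2$, a
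\emph{weak solution} is a family $f_t\ge0$ with constant mass and nonincreasing
energy such that
\[
\frac d{dt}\int f_t\varphi\,dv=\frac12\iint f_t(v)f_t(v_*)\,\bar\cA\varphi\,dv\,dv_*
\qquad(\varphi\in C^2_b).
\]
See~\cite{Vi98} for their existence.

\subsection{Entropy production and the linearized operator}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, and set
\[
h(f|M)=f\log\frac fM-f+M,\qquad \Psi(X,Y)=(X-Y)\log\frac XY .
\]
The relative entropy and the entropy production are
\[
H(f)=\int h(f|\mu)\,dv,\qquad
D(f)=\frac14\int B\,\Psi(ff_*,f'f'_*)\,dv\,dv_*\,d\sigma .
\]
We denote by $\cF(H_0)$ the set of $f\ge0$ with
$\int f\,(1,v,|v|^2)\,dv=(1,0,3)$ and $H(f)\le H_0$. A \emph{smooth solution}
is a nonnegative solution of~\eqref{eq:B} in
$C^1([0,\infty);\mathcal S(\R^3))$ that satisfies the $H$ theorem
\[
H(f_t)+\int_{t'}^tD(f_\tau)\,d\tau\le H(f_{t'})\qquad(0\le t'\le t).
\]

The linearized operator $L_B$ has the Dirichlet form
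\[
\jb{L_Bu,u}=\frac14\int B\,\Big(u'\sqrt{\mu'_*}+u'_*\sqrt{\mu'}
-u\sqrt{\mu_*}-u_*\sqrt\mu\Big)^2dv\,dv_*\,d\sigma .
\]
Its \emph{spectral gap} $\lambda_B$ is the infimum of this form over unit
vectors of $L^2$ orthogonal to $\sqrt\mu$, $v\sqrt\mu$ and $|v|^2\sqrt\mu$.
Linearization predicts that $H(f_t)$ decays like $e^{-2\lambda_Bt}$.

\subsection{Previous results and motivations}
It is proved in~\cite{MS} that $\lambda_B>0$ when $\gamma+\alpha\ge0$. The
converse, the sharp coercivity norms and the perturbative Cauchy theory are due
to Gressman and Strain~\cite{GS} and to Alexandre, Morimoto, Ukai, Xu and
Yang~\cite{AMUXY}.

For large data, exponential relaxation was obtained for hard potentials by
Mouhot~\cite{Mo06} with cutoff and by Tristani~\cite{Tr} without cutoff.
Carrapatoso~\cite{Ca} obtained it for the Landau equation with
$-1<\gamma<0$. For the Boltzmann equation with $\gamma<0$, algebraic rates go
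back to~\cite{TV00,CCL}. He and Ji~\cite{HJ} proved algebraic and stretched
exponential rates, with lower bounds, for moderately soft potentials. Near
equilibrium, Cao, He and Ji~\cite{CHJ} treat polynomial and stretched
exponential tails, and we do not claim that the exponent
$\gamma+\alpha\beta/2$ below is new in that regime. To our knowledge,
exponential relaxation of large solutions was not known for any $\gamma<0$.

Cercignani~\cite{Ce} conjectured the inequality $D(f)\ge cH(f)$. Bobylev and
Cercignani~\cite{BC} disproved it for cutoff kernels, even under bounds on
polynomial moments and Sobolev norms. Villani~\cite{Vi03}, following his work
with Toscani~\cite{TV99}, proved it for the non-physical kernels
$B\ge1+|z|^2$. For physical kernels he proved $D\ge c_\var H^{1+\var}$,
assuming many moments, many derivatives and a pointwise lower bound. He also
proposed $\gamma+\alpha\ge2$ as the condition for the linear inequality, and no
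inverse power law meets this condition. The subject is surveyed in~\cite{DMV}.

\subsection{Main theorems}
The first result identifies the tails for which the $H$ theorem is
exponential.

\begin{theorem}\label{th:relax}
Assume~\eqref{eq:kernel} with $-2<\gamma\le0$. Let $\beta\in(0,2]$ and
$\kappa=\gamma+\alpha\beta/2$.
\begin{itemize}
\item Suppose $\kappa\ge0$, and let $a,E,H_0>0$. There are constructive
constants $C,\lambda_0>0$, depending only on $B,\beta,a,E,H_0$, such that every
smooth solution with $f_0\in\cF(H_0)$ and $\int f_0e^{a|v|^\beta}dv\le E$
satisfies
\[
H(f_t)\le C\,e^{-\lambda_0t}\qquad(t\ge0).
\]
\item Suppose $\kappa>0$. For every $\lambda<\lambda_B$ the same solutions
satisfy $H(f_t)\le C_\lambda e^{-2\lambda t}$, where $C_\lambda$ depends only
on $\lambda,B,\beta,a,E,H_0$.
\item Suppose $\kappa<0$. Let $f_0\in\cF(H_0)$ satisfy
$\int_{|v|\ge R}f_0\,dv\ge e^{-a'R^\beta}$ for all large $R$, with $a'<1/2$ if$\beta=2$. For every weak solution with datum $f_0$ there is $C>0$ such that
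\[
\limsup_{t\to\infty}\ \exp\big(Ct^{\beta/(\beta-\kappa)}\big)\,
\|f_t-\mu\|_{L^1}=+\infty .
\]
In particular the relaxation is not exponential.
\end{itemize}
\end{theorem}

No smallness is assumed. The constants involve no derivative of $f_0$ and no
lower bound. By lower semicontinuity of $H$, the first two estimates therefore
hold for all weak solutions obtained as limits of smooth ones with uniform
bounds $E$ and $H_0$. For global smooth solutions we refer to~\cite{IS,ISV}.

The second result gives the optimal relation between $H$ and $D$.

\begin{theorem}\label{th:cerc}
Assume~\eqref{eq:kernel}. Let $f\in\cF(H_0)$ with $f\ne\mu$, and write
$H=H(f)$. The constants $c>0$ below are constructive and depend only on $B$,
$H_0$ and the stated moment bound.
\begin{itemize}
\item If $\int fe^{a|v|^\beta}dv\le E$ with $a>0$ and $\beta\in(0,2]$, then
\begin{equation}\label{eq:cercexp}
D(f)\ge\frac{c\,H}{[\log(e+1/H)]^{\nu}},\qquad
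\nu=\max\Big\{0,\ \frac{2-\gamma-\alpha}\beta-\frac{2-\alpha}2\Big\}.
\end{equation}
\item If $\int f|v|^kdv\le E$ with $k>2$, then
\begin{equation}\label{eq:cercpol}
D(f)\ge c\,H^{\frac{k-\gamma-\alpha}{k-2}}\,[\log(e+1/H)]^{1-\alpha/2}.
\end{equation}
\item Both estimates are optimal, \eqref{eq:cercexp} whenever $\nu>0$. More
precisely, if $E$ exceeds the corresponding moment of $\mu$, the class contains
a sequence with $H\to0$ along which the reverse inequality holds with another
constant.
\end{itemize}
Consequently, for such $E$, Cercignani's inequality $D\ge cH$ holds in the
exponential class if and only if
\[
\beta\ge\beta_*:=\frac{2\,(2-\gamma-\alpha)}{2-\alpha}.
\]
\end{theorem}

\subsection{Consequences for inverse power laws}
Consider the potential $r^{-(s-1)}$. For $3\le s<5$, relaxation is exponential
throughout the class of order $\beta$ exactly when $\beta\ge5-s$. For
$7/3<s<3$, even Gaussian tails do not suffice.

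The threshold of Theorem~\ref{th:cerc} is $\beta_*=(s+1)/(s-2)$. So
Cercignani's conjecture holds with stretched exponential tails for $s>5$, and
with Gaussian tails for $s=5$. These moments are propagated uniformly in time,
with a smaller $a$: see~\cite{Fo} for $s>5$, and Proposition~\ref{pr:mom} for
$s=5$. Hence $D(f_t)\ge cH(f_t)$ at all times along such solutions. For $s<5$
the inequality fails in every Gaussian class with $a<1/2$.

The two theorems place the conditions of Mouhot--Strain and of Villani in one
picture. The criterion for the dynamics is $\gamma+\alpha\beta/2\ge0$, which at
$\beta=2$ is the spectral gap condition. The criterion for the functional
inequality is $\gamma+\alpha+\beta(1-\alpha/2)\ge2$, which formally becomes
Villani's condition at $\beta=0$.

Heuristically, the difference is the following. Consider a population of mass
$e^{-L}$ at speed $R$. Each of its particles carries an entropy of order $R^2$.
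Collisions transferring momentum $K$ occur at rate $R^{\gamma+\alpha}K^{-\alpha}$,
and each produces an entropy $\min(K^2,L)$. The functional inequality thus
compares $R^{\gamma+\alpha}L^{1-\alpha/2}$ with $R^2$. The dynamics only needs
the weighted mass $\int fe^{a|v|^\beta}$ of this population to decay, and it
does so at rate $R^\kappa$.

We do not treat spatially inhomogeneous solutions, and we do not prove an upper
bound matching the third point of Theorem~\ref{th:relax}.

\subsection{Methods of the proof and plan of the paper}
Section~\ref{sec:tech} contains three lower bounds on $D(f)$ that are linear
down to $D(f)=0$. We first locate a Maxwellian near $f$ on balls. For this we
apply to $\sqrt f$ the method that Desvillettes~\cite{De89,De15} used for
$\log f$. We then reach large velocities through collisions with a prescribed
momentum transfer $K$. This is a dyadic version of the truncation
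$|v-v'|\le1$ of~\cite{MS}, and letting $K$ grow produces the gain
$L^{1-\alpha/2}$.

Section~\ref{sec:exp} proves the first two points of Theorem~\ref{th:relax}.
We add to $H$ a weighted distance to $\mu$, which is quadratic near $\mu$ and
linear far from it. The sum satisfies the linear inequality that $H$ alone
violates. The moment estimates follow Bobylev~\cite{Bo} and
Fournier~\cite{Fo}. Section~\ref{sec:slow} proves the third point, and
Section~\ref{sec:cerc} proves Theorem~\ref{th:cerc}.

We write $\jb v=(1+|v|^2)^{1/2}$ and $B_R=\{|v|\le R\}$. The constants $c,C>0$
may change from line to line. They depend only on the parameters of the
statement being proved.

\section{Technical estimates on the entropy production}\label{sec:tech}

Throughout this section $f\in\cF(H_0)$, $D=D(f)<\infty$, and
$\omega=\jb v^{\gamma+\alpha}$. Note that $\int\omega f\le C$. We discard the
classical case $D=0$, in which $f=\mu$.

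\begin{proposition}\label{pr:coer}
There are $\Lambda\ge1$ and $\delta_0\in(0,1/e)$, depending only on $B$ and
$H_0$, with the following properties. First,
\begin{equation}\label{eq:Lp}
\int_{f\ge\Lambda\jb v}\jb v^{\gamma+2\alpha/3}f^{1+\alpha/3}\,dv\le CD .
\end{equation}
Second, if $D\le\delta_0$, there is a Maxwellian $M$, whose density, mean
velocity and temperature lie in a fixed compact subset of
$(0,\infty)\times\R^3\times(0,\infty)$, such that
\begin{gather}
\int\omega\,(\sqrt f-\sqrt M)^2\,dv\le CD,\label{eq:hell}\\
\int_{f\ge2M}\omega\,\ell^{1-\alpha/2}f\,dv\le CD,\qquad
\ell=\min\Big\{\log\frac fM,\ \jb v^2,\ \log\frac1D\Big\}.\label{eq:gain}
\end{gather}
\end{proposition}

We use the elementary inequalities
\begin{equation}\label{eq:elem}
\Psi(X,Y)\ge4(\sqrt X-\sqrt Y)^2,\qquad
\eta X\le\Psi(X,Y)+\eta e^\eta Y\quad(\eta>0).
\end{equation}
The energy bound gives $\int_{B_3}f\ge2/3$. With the entropy bound, it provides
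$c_0>0$ such that
\begin{equation}\label{eq:S}
S=\{v\in B_3:\ f(v)\ge c_0\}\quad\text{has measure at least }c_0 .
\end{equation}

We also parametrize collisions by $n\in\Sp$, through $v'=v-(z\cdot n)n$ and
$v'_*=v_*+(z\cdot n)n$. For fixed $n$ this is an isometric involution of
$\R^6$, and it changes the sign of $z\cdot n$. Since
$\sin(\theta/2)=|z\cdot n|/|z|$ and $d\sigma=2\sin(\theta/2)\,dn$,
\begin{equation}\label{eq:nrep}
D\ge c\int_{0<z\cdot n\le|z|/2}
\frac{|z|^{\gamma+\alpha+1}}{(z\cdot n)^{1+\alpha}}\,
\Psi(ff_*,f'f'_*)\,dn\,dv\,dv_* .
\end{equation}
If $|z|\ge2K$, the band $\{n:K\le z\cdot n\le2K\}$ has area $2\pi K/|z|$.

\begin{lemma}\label{le:core}
Let $g=\sqrt f$. If $D\le\delta_0$, there is a Maxwellian $M=m^2$, with
parameters in a fixed compact set, such that
$\|g-m\|_{L^2(B_R)}\le C_R\sqrt D$ for every $R\ge4$.
\end{lemma}

\begin{proof}
Let $G=gg_*$ and $\bar G=(4\pi)^{-1}\int_{\Sp}g'g'_*\,d\sigma$. The product
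$g'g'_*$ is even in $\sigma$, and $\gamma<2$. So~\eqref{eq:elem} and Jensen's
inequality give
\[
\iint_{B_R\times B_R}|z|^2(G-\bar G)^2\,dv\,dv_*\le C_RD .
\]
The function $\bar G$ depends only on $v+v_*$ and $|z|$. It is therefore
annihilated by the divergence-free vector fields
\[
X_{ij}=z_i(\partial_{v_j}-\partial_{v_{*j}})-z_j(\partial_{v_i}-\partial_{v_{*i}}).
\]
Hence, for $\varphi,\chi\in C_c^\infty(B_R)$,
\begin{equation}\label{eq:X}
\Big|\iint gg_*\,X_{ij}(\varphi\chi_*)\,dv\,dv_*\Big|
\le C_R\sqrt D\,\|\varphi\|_{H^1}\|\chi\|_{H^1}.
\end{equation}

Fix $0\le\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. By~\eqref{eq:S}, the
Gram matrix of $1,v_1,v_2,v_3$ in $L^2(\zeta g\,dv)$ has eigenvalues in
$[c,C]$. So there are functions $\chi_i$, each equal to $\zeta$ times an affine
function with bounded coefficients, such that $\int g\chi_i=0$ and
$\int g\chi_iv_l=\delta_{il}$. Put
\[
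P_{ij}=\int g\,\partial_j\chi_i,\qquad
q_{ij}=\int g\,(v_j\partial_i-v_i\partial_j)\chi_i .
\]
These numbers are bounded. For $i\ne j$, inequality~\eqref{eq:X} with
$\chi=\chi_i$ reads
\begin{equation}\label{eq:X2}
\Big|\int g\,\big[\partial_j\varphi+(q_{ij}-P_{ii}v_j+P_{ij}v_i)\varphi\big]dv\Big|
\le C_R\sqrt D\,\|\varphi\|_{H^1}.
\end{equation}
The choice $\varphi=\chi_i$ gives $|P_{ij}|\le C\sqrt D$. The choice
$\varphi=\chi_j$ gives $|P_{jj}-P_{ii}|\le C\sqrt D$.

Let $\rho=P_{11}$, let $q_j=q_{ij}$ for some $i\ne j$, and put
$\tilde m=\exp(q\cdot v-\rho|v|^2/2)$. Using $\varphi/\tilde m$
in~\eqref{eq:X2}, we obtain
$\|\nabla(g/\tilde m)\|_{H^{-1}(B_R)}\le C_R\sqrt D$. Recall Ne\v cas'
inequality~\cite[Chapter~IV]{BF}: on a ball,
$\|w\|_{L^2}\le C\|\nabla w\|_{H^{-1}}$ for every $w\in L^2$ of mean zero. It
yields the claimed estimate with $m=m_0\tilde m$, where $m_0$ is the mean of
$g/\tilde m$ on $B_3$. By~\eqref{eq:S}, $c\le m_0\le C$.

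It remains to bound $\rho$ from below. If $\rho\le R^{-2}$, then
$m^2(v)+m^2(-v)\ge2m_0^2/e$ on $B_R$. Hence
\[
cR^3\le\|m\|_{L^2(B_R)}^2\le(1+C_R\sqrt D)^2 .
\]
This is impossible if we fix $R$ large and then $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:coer}]
\emph{Step 1: large values of $f$.}
Fix $r_0>0$ so small that $S_v=S\setminus(v+B_{r_0})$ has measure at least
$c_0/2$ for every $v$. For $v_*\in S_v$, the length $|z|$ is comparable to
$\jb v$. Let $A$ be a large constant and $\Lambda=A(4/r_0)^3$. For $v$ with
$f(v)\ge\Lambda\jb v$, set
\[
K=\Big(\frac{A\jb v}{f(v)}\Big)^{1/3}\le\frac{r_0}4,\qquad
T=\{(v_*,n):v_*\in S_v,\ K\le z\cdot n\le2K\}.
\]
Then $|T|\ge cK/\jb v$. Write $v_*=v-tn+\xi$ with $\xi\perp n$, so that
$v'=v-tn$ and $v'_*=v+\xi$. On $T$ we have $t\in[K,2K]$, the vector $\xi$ lies
in a disc of radius $3$, and $|\xi|\ge|z|/2\ge c\jb v$. Therefore
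\[
\int_Tf'\le\frac{9\pi}{K^2},\qquad
\int_Tf'_*\le2\pi K\int_{|\xi|\ge c\jb v}\frac{f(v+\xi)}{|\xi|}\,d\xi
\le\frac{CK}{\jb v}.
\]
So the mean of $f'$ on $T$ is at most $Cf(v)/A$, and the mean of $f'_*$ is at
most $C$. By Markov's inequality, $f'f'_*\le Cf(v)/A$ on at least half of $T$.
Since $ff_*\ge c_0f(v)$, we have $\Psi\ge cf(v)$ there once $A$ is large. The
contribution of $v$ to~\eqref{eq:nrep} is thus at least
$c\,\omega K^{-\alpha}f(v)$. This is~\eqref{eq:Lp}.

\smallskip
\emph{Step 2: collisions of size $K$.}
For $K\ge10$, consider the measure
\[
d\pi_K=\mathbf 1_{\{|v_*|\le3,\ |z|\ge4K,\ K\le z\cdot n\le2K\}}\,
\frac{|z|^{\gamma+\alpha+1}}K\,dn\,dv\,dv_* .
\]
By~\eqref{eq:nrep},
\begin{equation}\label{eq:dyadic}
\sum_{K\text{ dyadic}}K^{-\alpha}\int\Psi\,d\pi_K\le CD .
\end{equation}
The image of $\pi_K$ in the variables $(v,v_*)$ has density
$2\pi|z|^{\gamma+\alpha}\mathbf 1_{|v_*|\le3,\,|z|\ge4K}$. This density is at
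most $C\omega(v)$, and it is at least $c\,\omega(v)$ if $|v|\ge5K$ and
$|v_*|\le3$.

On the support of $\pi_K$ we have $|z|/3\le|v'|\le2|z|$ and
$K/2\le|v'_*|\le3K$. Changing variables at fixed $n$, we find that the image of
$\pi_K$ in the variables $(v',v'_*)$ has density at most
\begin{equation}\label{eq:post}
C\,\omega(v')\,\mathbf 1_{|v'|\ge K}\,\mathbf 1_{K/2\le|v'_*|\le3K}.
\end{equation}

\smallskip
\emph{Step 3: proof of~\eqref{eq:hell}.}
Take $m$ from Lemma~\ref{le:core} and let $u=g-m$. Since $mm_*=m'm'_*$,
\[
um_*=u'm'_*+g'u'_*-gu_*-(g'g'_*-gg_*).
\]
We square this identity and integrate against $\pi_K$. Step~2
and~\eqref{eq:elem} give
\[
c\int_{|v|\ge5K}\omega u^2\le Ce^{-cK^2}\int\omega u^2
+C\Big(\int\omega f\Big)\int_{B_{3K}}u^2+CK^\alpha D .
\]
By Lemma~\ref{le:core}, both $\int_{B_{3K}}u^2$ and $\int_{B_{5K}}\omega u^2$
are at most $C_KD$. Since $\int\omega u^2$ is finite, a large fixed $K$
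gives~\eqref{eq:hell}.

\smallskip
\emph{Step 4: proof of~\eqref{eq:gain}.}
Let $\var>0$ be small and $K_0$ large. For dyadic $K$ with
$K_0^2\le K^2\le\log(1/D)$, put
\[
A_K=\{v:\ |v|\ge5K,\ f(v)\ge e^{2\var K^2}M(v)\}.
\]
The second inequality in~\eqref{eq:elem}, with $\eta=\var K^2$, gives
\begin{equation}\label{eq:AK}
c\,\var K^2\int_{A_K}\omega f\le\int\Psi\,d\pi_K
+\var K^2e^{\var K^2}\int_{v\in A_K}f'f'_*\,d\pi_K .
\end{equation}
We bound $f'f'_*$ by $4(M'+u'^2)(M'_*+u_*'^2)$. The product $M'M'_*=MM_*$
contributes at most $Ce^{-2\var K^2}\int_{A_K}\omega f$ to the last integral.
For $K_0$ large, this is absorbed by the left side of~\eqref{eq:AK}.

By~\eqref{eq:hell} and $\gamma+\alpha>-3$, we have $\int_{B_{3K}}u^2\le CK^3D$.
In view of~\eqref{eq:post}, the other three products contribute at most
\[
CK^3(e^{-cK^2}+D)\,D\le CK^3e^{-c'K^2}D,
\]
where we used $D\le e^{-K^2}$. Choose $\var=c'/2$, multiply~\eqref{eq:AK} by
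$K^{-\alpha}$, and sum. With~\eqref{eq:dyadic} we obtain
\[
\sum_KK^{2-\alpha}\int_{A_K}\omega f\le CD .
\]
If $\ell(v)$ exceeds a large constant, then $v\in A_K$ for an admissible $K$
with $K^2$ comparable to $\ell(v)$. On the rest of $\{f\ge2M\}$ we have
$\ell^{1-\alpha/2}f\le Cu^2$, and~\eqref{eq:hell} applies.
\end{proof}

We record a consequence of~\eqref{eq:Lp}. Let
$\Omega=\{f\ge\Lambda e^{\jb v^2}\}$, and let $M$ be either $\mu$ or the
Maxwellian above. On $\Omega$ we have
$h(f|M)\le Cf\log f\le C\jb v^{-3}f^{1+\alpha/6}$. Outside $\Omega$ we have
$\log(f/M)\le C\jb v^2$. Hence, for all $N\ge1$,
\begin{equation}\label{eq:Omega}
\begin{gathered}
\int_{\Omega\cap\{f\ge N\}}h(f|M)\,dv\le CN^{-\alpha/6}D,\\
h(f|M)\le C\jb v^2(\sqrt f-\sqrt M)^2\quad\text{outside }\Omega .
\end{gathered}
\end{equation}

\section{Proof of Theorem~\ref{th:relax} for $\kappa\ge0$}\label{sec:exp}

In this section $f$ is a smooth solution as in the theorem, and
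$|\gamma|\le\alpha\beta/2$. We write $x=|v|^2$, $x_*=|v_*|^2$, $x'=|v'|^2$ and
$r^2=x+x_*$. A pair $(v,v_*)$ is called \emph{near} if
$|z|\le\frac1{10}\max(|v|,|v_*|)$, and \emph{far} otherwise. For far pairs,
$|z|$ is comparable to $r$.

\subsection{Uniform propagation of the tails}
The following Povzner inequality is a variant of the one in~\cite{Fo}.

\begin{lemma}\label{le:pov}
For every integer $p\ge1$,
\[
\int b\,(x'^p-x^p)\,d\sigma\le-I_px^p+J_px_*^p
+C\sum_{k=1}^{p-1}\binom pk(p-k)^{\alpha/2}x^{p-k}x_*^k ,
\]
where $I_p\ge cp^{\alpha/2}$, $0\le J_p\le C$, and $I_p-J_p\ge cp^{\alpha/2}$
if $p\ge2$.
\end{lemma}

\begin{proof}
Let $\tau=\sin^2(\theta/2)\in(0,1/2]$. For a suitable azimuth $\phi$,
\begin{equation}\label{eq:xprime}
x'=(1-\tau)x+\tau x_*+2\sqrt{\tau(1-\tau)}\,|v\wedge v_*|\cos\phi .
\end{equation}
The mean of $x'^p$ in $\phi$ increases if $|v\wedge v_*|$ is replaced by
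$|v||v_*|$. It is therefore at most the mean of
$|\sqrt{(1-\tau)x}+\sqrt{\tau x_*}\,e^{i\phi}|^{2p}$, which equals
\[
\sum_{k=0}^p\binom pk^2\big((1-\tau)x\big)^{p-k}(\tau x_*)^k .
\]
The measure $b\,d\sigma$ is comparable to $\tau^{-1-\alpha/2}d\tau\,d\phi$. Put
$I_p=\int b\,[1-(1-\tau)^p]\,d\sigma$ and $J_p=\int b\,\tau^pd\sigma$. Their
bounds follow from $1-(1-\tau)^p-\tau^p\ge c\min(p\tau,1)$, valid for $p\ge2$.
Finally, for $1\le k\le p-1$,
\[
\binom pk\int_0^1\tau^{k-1-\alpha/2}(1-\tau)^{p-k}d\tau
=\frac{p!\,\Gamma(k-\alpha/2)}{k!\,\Gamma(p+1-\alpha/2)}
\le C\Big(\frac pk\Big)^{\alpha/2},
\]
and $p/k\le2(p-k)$.
\end{proof}

For $\var\in(0,1)$, define $c_p=c_p(\var)=\var^p/(p!)^{2/\beta}$. Since
$\beta\le2$,
\begin{equation}\label{eq:cp}
\binom pkc_p\le c_kc_{p-k},\qquad
\sum_{p\ge2}p^{\alpha/2}c_px^p\ge c\,(1+\var x)^{\alpha\beta/4}\sum_{p\ge2}c_px^p ,
\end{equation}
with $c$ independent of $\var$. To see the second bound, note that the terms
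$c_px^p$ at least double at each step up to the index
$\lfloor(\var x/2)^{\beta/2}\rfloor$. The indices from there on thus carry at
least half of the sum.

\begin{proposition}\label{pr:mom}
There is $\var_0>0$ such that $m_p:=\int f_t|v|^{2p}dv\le1/c_p(\var_0)$ for all
$t\ge0$ and $p\ge1$. Consequently $\sup_t\int f_te^{a_1|v|^\beta}dv\le C$ for
some $a_1>0$.
\end{proposition}

\begin{proof}
We claim that for $p\ge2$ and all pairs,
\begin{multline}\label{eq:twobody}
\bar\cA|v|^{2p}\le r^\gamma\Big[-cp^{\alpha/2}(x^p+x_*^p)\\
+C\sum_{k=1}^{p-1}\binom pk(p-k)^{\alpha/2}
\big(x^{p-k}x_*^k+x_*^{p-k}x^k\big)\Big].
\end{multline}
For far pairs this is Lemma~\ref{le:pov}. For near pairs, let
$X=\max(x,x_*)$. By~\eqref{eq:taylor} and $\gamma>-2$, the left side is at most
$Cr^\gamma p^2(1.21X)^p$. The sum on the right is at least
$(x+x_*)^p-x^p-x_*^p\ge c(1.81X)^p$. So~\eqref{eq:twobody} holds for $C$ large.

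Let $d_p=\int f\,|v|^{2p}\jb v^\gamma dv$. We integrate~\eqref{eq:twobody} over
$\{r\ge1\}$, where $r^\gamma\le C\min(\jb v^\gamma,\jb{v_*}^\gamma)$. On
$\{r\le1\}$ we use $|\bar\cA|v|^{2p}|\le Cp^2$. Since $\int_{B_3}f\ge2/3$, we
obtain
\[
\frac{dm_p}{dt}\le-cp^{\alpha/2}d_p
+C\sum_{k=1}^{p-1}\binom pk(p-k)^{\alpha/2}d_{p-k}m_k+Cp^2 .
\]
Put $Z_n=\sum_{p=1}^nc_pm_p$ and $Y_n=\sum_{p=2}^np^{\alpha/2}c_pd_p$. Since
$d_1\le m_1=3$, the first bound in~\eqref{eq:cp} gives, for $\var\le1/2$,
\[
\frac{dZ_n}{dt}\le-cY_n+CZ_n(Y_n+3\var)+C\var^2 .
\]
Hence there is $\delta\in(0,1)$, independent of $\var$ and $n$, such that
\begin{equation}\label{eq:Zn}
\frac{dZ_n}{dt}\le-cY_n+C\var\qquad\text{whenever }Z_n\le\delta .
\end{equation}

The condition $\kappa\ge0$ implies
$(1+\var x)^{\alpha\beta/4}\jb v^\gamma\ge\var^{|\gamma|/2}$. The second bound
in~\eqref{eq:cp} then gives
\begin{equation}\label{eq:Yinf}
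Y_\infty\ge c\,\var^{|\gamma|/2}(Z_\infty-3\var).
\end{equation}
The moment assumption gives $m_p(0)\le C^p(p!)^{2/\beta}$. So
$Z_\infty(0)\le\delta/2$ for small $\var$.

Suppose that $Z_\infty(t_0)\le\delta/2$. For small $\var$, \eqref{eq:Zn} keeps
every $Z_n$ below $\delta$ on $[t_0,t_0+1]$. Integrate~\eqref{eq:Zn} between
any two times in this interval, and let $n\to\infty$ by monotone convergence.
Then~\eqref{eq:Yinf} and Gr\"onwall's lemma give, on this interval,
\[
Z_\infty(t)\le\max\big\{Z_\infty(t_0),\ 3\var+C\var^{1-|\gamma|/2}\big\}.
\]
This is at most $\delta/2$ for a small $\var=\var_0$, because $|\gamma|<2$. By
induction, $Z_\infty\le\delta/2$ at all times. The last assertion follows from
$\int f|v|^{\beta j}dv\le C^jj!$, which is a consequence of H\"older's
inequality.
\end{proof}

We can now replace $M$ by $\mu$ in Proposition~\ref{pr:coer}. We have
$\omega\ge1$, and the fourth moment of $f_t$ is bounded. So if $D\le\delta_0$,
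\eqref{eq:hell} and the Cauchy--Schwarz inequality give
$\int|f-M|\jb v^2\le C\sqrt D$. The parameters of $M$ are then within
$C\sqrt D$ of those of $\mu$. Therefore, whatever the size of $D=D(f_t)$,
\begin{equation}\label{eq:hellmu}
\int(\sqrt f-\sqrt\mu)^2\,dv\le C\min(1,D).
\end{equation}

\subsection{A weighted distance to equilibrium}
Fix $\var_1\ll\var_0$. From now on $c_p=c_p(\var_1)$, and
\[
W(v)=\sum_{p\ge0}c_p|v|^{2p},\qquad \psi(y)=\sqrt{1+(y-1)^2}-1,\qquad
F=\mu\,\psi(f/\mu).
\]
The function $F$ is comparable to $(\sqrt f-\sqrt\mu)^2$. The weight $W$ grows
faster than any polynomial, and
\[
W+|\nabla W|+|\nabla^2W|\le C\exp\big(C\var_1^{\beta/2}|v|^\beta\big),
\]
with constants in the exponent independent of $\var_1$. Define
$\cW(f)=\int WF\,dv$. It is bounded along the solution by
Proposition~\ref{pr:mom}.

\begin{proposition}\label{pr:W}
For $\var_1$ small enough we have, in time-integrated form,
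\[
\frac{d\cW}{dt}\le-c\int\jb v^\kappa WF\,dv+CD .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a convexity inequality.}
Let $y=f/\mu$, and denote by $\dot\psi$ the derivative of $\psi$. We have
\[
Q(f,f)=\mu\int B\mu_*\big[y'_*(y'-y)+y(y'_*-y_*)\big]\,dv_*\,d\sigma .
\]
By convexity, $\dot\psi(y)(y'-y)\le\psi(y')-\psi(y)$. Hence
\[
\dot\psi(y)\,Q(f,f)\le Q(f,F)+\big(y\dot\psi(y)-\psi(y)\big)\,Q(f-\mu,\mu).
\]
Moreover $|y\dot\psi-\psi|\le2\min(|y-1|,1)$. Multiplying by $W$ and
integrating, we get
\begin{equation}\label{eq:kato}
\begin{gathered}
\frac{d\cW}{dt}\le\int F(v)\Big(\int f_*\,\cA W\,dv_*\Big)dv+2\Sigma,\\
\Sigma=\int W\min(|y-1|,1)\,|Q(f-\mu,\mu)|\,dv .
\end{gathered}
\end{equation}

To justify this computation, replace $b$ by $\min(b,j)$ and $W$ by a partial
sum. All integrals then converge absolutely. Since $f_t\in\mathcal S$ and
$\dot\psi$ is bounded, we may let $j\to\infty$. In the estimates below, the
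positive terms for a partial sum are bounded by those for $W$, and the negative
term converges monotonically. So we may argue directly with $W$.

\smallskip
\emph{Step 2: the first term of~\eqref{eq:kato}.}
Consider far pairs. For $k\ge1$ we have
$r^\gamma x_*^k\le C\jb v^\gamma(1+x_*^k)$. If $|v|\ge4$, every $v_*\in B_3$ is
far from $v$. By Lemma~\ref{le:pov} and~\eqref{eq:cp}, far pairs contribute to
$\int f_*\cA W\,dv_*$ at most
\[
\jb v^\gamma\Big[-c\,\mathbf 1_{|v|\ge4}\sum_{p\ge1}p^{\alpha/2}c_px^p
+C\sum_{k\ge1}c_k(1+m_k)\sum_{j\ge0}(1+j^{\alpha/2})c_jx^j\Big].
\]
By Proposition~\ref{pr:mom}, $\sum_{k\ge1}c_k(1+m_k)\le C\var_1/\var_0$. Thus,
for small $\var_1$, the second bound in~\eqref{eq:cp} shows that this
contribution is at most $-c\jb v^\kappa W+C$.

By~\eqref{eq:taylor}, near pairs contribute at most
\[
C\exp\big(C\var_1^{\beta/2}|v|^\beta\big)\int_{\rm near}f_*\,|z|^{1+\gamma}\,dv_* .
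\]
We claim that the last integral is at most $C(1+D)e^{-c|v|^\beta}$, with $c$
independent of $\var_1$. On the near set, $0.9|v|\le|v_*|\le2|v|$. So the mass
of $f$ there is at most $Ce^{-c|v|^\beta}$, which proves the claim if
$\gamma\ge-1$.

If $\gamma<-1$, then~\eqref{eq:Lp} bounds the $L^{1+\alpha/3}$ norm of $f$ on
the near set by $C\jb v^C(1+D)$. Since $|\gamma|\le\alpha<2$, we have
$(|\gamma|-1)(3+\alpha)<3\alpha$. So $|z|^{1+\gamma}$ is locally in $L^{q'}$,
where $q'$ is the conjugate of some $q\in(1,1+\alpha/3)$. The claim follows
from H\"older's inequality and interpolation between $L^1$ and
$L^{1+\alpha/3}$.

For small $\var_1$ we conclude that
\begin{equation}\label{eq:drift}
\int f_*\,\cA W\,dv_*\le-c\jb v^\kappa W+C(1+D).
\end{equation}

\smallskip
\emph{Step 3: the term $\Sigma$.}
The change of variables $v\mapsto v'$ of the cancellation lemma~\cite{ADVW}
gives $Q(g,\mu)(v)=\int g(v_*)\,\mathsf q(v,v_*)\,dv_*$, where
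\[
\mathsf q(v,v_*)=|z|^\gamma\int b\,
\Big[\frac{\mu(v+\xi)}{\cos^{3+\gamma}(\theta/2)}-\mu(v)\Big]d\sigma .
\]
Here $\xi\perp z$ has length $|z|\tan(\theta/2)$, and its direction is given by
the azimuth of $\sigma$. Taylor's formula yields
\[
|\mathsf q|\le C|z|^\gamma\jb v^4\jb{v_*}^4
\sup_{\xi\perp z,\ |\xi|\le|z|}\mu(v+\xi).
\]
For such $\xi$, the map $(v+\xi,v_*)\mapsto(v,v_*+\xi)$ is a collision of angle
at most $\pi/2$. Energy conservation, and~\eqref{eq:xprime} applied to this
collision and to its inverse, give
\[
\mu(v+\xi)\mu(v_*)=\mu(v)\mu(v_*+\xi),\quad
|v+\xi|\ge|v|-\frac{|v_*|}{\sqrt2},\quad
|v_*+\xi|\ge|v_*|-\frac{|v|}{\sqrt2}.
\]
The first and third relations imply
\begin{equation}\label{eq:row}
\int|\mathsf q|\,\mu_*\,dv_*\le C\jb v^{11}\mu(v).
\end{equation}
The second implies
\begin{equation}\label{eq:col}
\int\jb v^{12}W(v)\,|\mathsf q|\,dv\le C\jb{v_*}^{-1}W(v_*).
\end{equation}
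Indeed, on $\{|v|\ge0.9|v_*|\}$ we have $\mu(v+\xi)\le e^{-|v|^2/50}$, while
$W\le e^{\var_1|v|^2}$; this region contributes at most $C$. On its complement
we use $W(0.9v_*)\le C_k\jb{v_*}^{-k}W(v_*)$, which holds for every $k$ by
termwise comparison of the series.

Distinguishing the cases $|y_*-1|\ge1$ and $|y_*-1|\le1$, we see that
\[
|y_*-1|\min(|y-1|,1)\le C\big(\jb v^{12}\psi(y_*)+\jb v^{-12}\psi(y)\big).
\]
With~\eqref{eq:row} and~\eqref{eq:col}, this gives
$\Sigma\le C\int\jb v^{-1}WF\,dv$.

\smallskip
\emph{Step 4: conclusion.}
Since $\kappa\ge0$, the bound on $\Sigma$ is absorbed by the negative term
of~\eqref{eq:drift} outside a fixed ball. Therefore
\[
\frac{d\cW}{dt}\le-c\int\jb v^\kappa WF\,dv+C(1+D)\int F\,dv .
\]
By~\eqref{eq:hellmu}, the last term is at most $CD$.
\end{proof}

\begin{proof}[Proof of the first point in Theorem~\ref{th:relax}]
By~\eqref{eq:Omega} we have $H\le C(\cW+D)$. For a small fixed $\eta>0$,
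Proposition~\ref{pr:W} and the $H$ theorem give
\[
\frac d{dt}(H+\eta\cW)\le-\frac D2-c\eta\cW\le-\lambda_0(H+\eta\cW).
\]
Since $\cW(f_0)\le C$, both $H$ and $\cW$ are at most $Ce^{-\lambda_0t}$.
\end{proof}

\subsection{The rate of the spectral gap}
We now assume $\kappa>0$.

\begin{lemma}\label{le:gap}
For all $R,\delta>0$ there is $\delta_1>0$ such that every $f\in\cF(H_0)$ with
$H(f)+\cW(f)\le\delta_1$ satisfies
\[
2\lambda_B\int_{B_R}h(f|\mu)\,dv\le D(f)+\delta\,\big(D(f)+\cW(f)\big).
\]
\end{lemma}

\begin{proof}
Suppose that a sequence $f_n$ with $H(f_n)+\cW(f_n)\to0$ violates the
inequality. Then $D(f_n)\le2\lambda_BH(f_n)\to0$. Put
\[
\epsilon_n^2=D(f_n)+\cW(f_n),\qquad u_n=\frac{\sqrt{f_n}-\sqrt\mu}{\epsilon_n}.
\]
The sequence $u_n$ is bounded in $L^2(W\,dv)$. Along a subsequence,
$u_n\rightharpoonup u$ and $D(f_n)/\epsilon_n^2\to d\le1$. For
$\chi\in\{1,v_i,|v|^2\}$ we have
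$2\int\sqrt\mu\,u_n\chi=-\epsilon_n\int u_n^2\chi\to0$. So $u$ is orthogonal to
$\sqrt\mu\,\chi$.

Let $L_j$ be the linearized operator with the bounded kernel $\min(B,j)$. By
Grad's theorem~\cite{Gr}, $L_j=\nu_j-K_j$ with $K_j$ compact on $L^2$. The
collision frequency $\nu_j$ is bounded, and $\inf_{B_R}\nu_j\to\infty$ as
$j\to\infty$. For this kernel, the $L^2$ norm of
$u_n'u_{n*}'-u_nu_{n*}$ on the space of collisions is at most
$C_j\|u_n\|_{L^2}^2$. The first inequality in~\eqref{eq:elem} therefore gives
\[
4\jb{L_ju_n,u_n}\le D(f_n)/\epsilon_n^2+o(1).
\]
By the compactness of $K_j$,
\[
\jb{L_ju,u}+\limsup_{n\to\infty}\int\nu_j(u_n-u)^2\,dv\le\frac d4 .
\]
Letting $j\to\infty$, we find that $u_n\to u$ strongly in $L^2(B_R)$ and that
$4\lambda_B\|u\|_{L^2}^2\le d$.

Fix $\eta>0$ small and $N>\Lambda e^{1+R^2}$, and split $B_R$ into three parts.
Where $|f_n/\mu-1|\le\eta$, we have $h(f_n|\mu)\le(2+C\eta)\epsilon_n^2u_n^2$.
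The part where $|f_n/\mu-1|>\eta$ and $f_n\le N$ has measure tending to zero,
and $h(f_n|\mu)\le C_N\epsilon_n^2u_n^2$ there. By strong convergence, it
contributes $o(\epsilon_n^2)$. By~\eqref{eq:Omega}, the part where $f_n>N$
contributes at most $CN^{-\alpha/6}\epsilon_n^2$. Letting $n\to\infty$, then
$\eta\to0$ and $N\to\infty$, we obtain
\[
\limsup_{n\to\infty}\frac{2\lambda_B}{\epsilon_n^2}\int_{B_R}h(f_n|\mu)\,dv
\le4\lambda_B\|u\|_{L^2}^2\le d .
\]
But by assumption the left side is at least $d+\delta$.
\end{proof}

\begin{proof}[Proof of the second point in Theorem~\ref{th:relax}]
Since $\jb v^\kappa\to\infty$, Proposition~\ref{pr:W} and~\eqref{eq:hellmu}
give a constant $C_1\ge1$ such that
\[
\frac{d\cW}{dt}\le-(2\lambda_B+1)\cW+C_1D .
\]
Fix $\delta\in(0,1)$ and let $\eta=\delta/C_1$. By~\eqref{eq:Omega}, we can
choose $R$ so that $2\lambda_B\int_{|v|>R}h(f|\mu)\le\frac\eta2(D+\cW)$. Since
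$H+\cW\le Ce^{-\lambda_0t}$, Lemma~\ref{le:gap} applies with $\eta/2$ in place
of $\delta$ after a time $t_1$ that depends only on the parameters. For
$t\ge t_1$ we thus have $2\lambda_BH\le(1+\delta)D+\eta\cW$. Consequently
\[
\frac d{dt}(H+\eta\cW)\le-(1-\delta)D-(2\lambda_B+1)\eta\cW
\le-2\lambda_B\,\frac{1-\delta}{1+\delta}\,(H+\eta\cW).
\]
As $\delta$ is arbitrary, the result follows.
\end{proof}

\section{Proof of Theorem~\ref{th:relax} for $\kappa<0$}\label{sec:slow}

We show that the particles of speed $R$ cannot disappear faster than
$e^{-CR^\kappa t}$. We may assume that
$\int_0^\infty\|f_t-\mu\|_{L^1}dt<\infty$, since otherwise the conclusion is
clear.

Let $\chi:\R^3\to[0,1]$ be smooth, equal to $1$ on $B_{1/2}$, positive for
$|v|<1$ and zero for $|v|\ge1$. Put
\[
P=AR^\beta,\qquad \Phi(v)=\exp\big(-P\chi(v/R)\big).
\]
Fix $q<1$ close to $1$, and then $A$ large. Since $a'<1/2$ when $\beta=2$,
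there is $a''>a'$ such that for large $R$,
\begin{equation}\label{eq:muPhi}
\int\mu\Phi\,dv\le\int_{|v|\ge qR}\mu\,dv+\exp\big(-P\min_{B_q}\chi\big)
\le e^{-a''R^\beta}.
\end{equation}
From now on the constants may depend on $A$. Note that $P\le AR^2$.

Let $y=|z|/R$. We use $\Phi'-\Phi\ge\Phi\,(\log\Phi'-\log\Phi)$ for
$\theta\le\theta_0$, and $\Phi'-\Phi\ge-\Phi$ for $\theta>\theta_0$.
By~\eqref{eq:taylor},
\begin{equation}\label{eq:lower}
\cA\Phi\ge-C\,\Phi(v)\,|z|^\gamma
\big[\theta_0^{2-\alpha}P(y+y^2)+\theta_0^{-\alpha}\big].
\end{equation}
The last term is absent when $\theta_0=\pi/2$.

First consider the pairs with $|z|>R/P$. There are four cases.
\begin{itemize}
\item If $|v|\le R/2$, then $\Phi$ is minimal at $v$, so $\cA\Phi\ge0$.
\item If $|v|\ge2R$, then $\Phi'=\Phi=1$ unless $|v'-v|\ge|v|/2$. This requires
$|z|\ge|v|/2$ and $\theta\ge|v|/|z|$. Hence
$\cA\Phi\ge-CR^\gamma\jb{v_*}^2\Phi$.
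\item If $R/2\le|v|\le2R$ and $|v_*|\le R/4$, then $y$ is comparable to $1$.
Taking $\theta_0=P^{-1/2}$ in~\eqref{eq:lower} gives
$\cA\Phi\ge-CR^\gamma P^{\alpha/2}\Phi$.
\item If $R/2\le|v|\le2R$ and $|v_*|>R/4$, we take $\theta_0=\pi/2$. Since
$y>1/P$ and $P\le AR^2$, we get
$\cA\Phi\ge-CR^\gamma(P+P^{|\gamma|}+|v_*|^2)\Phi$.
\end{itemize}

Next consider the pairs with $|z|\le R/P$. On the ball of diameter $[v,v_*]$,
the function $\Phi$ is comparable to $\Phi(v)$. It is constant there if
$|v_*|\le R/4$. So~\eqref{eq:taylor} gives
\[
|\bar\cA\Phi|\le C|z|^{2+\gamma}(P/R)^2\,\Phi(v)\,\mathbf 1_{|v_*|>R/4}
\le CR^\gamma P^{|\gamma|}\,\Phi(v)\,\mathbf 1_{|v_*|>R/4}.
\]

The mass of $f_t$ outside $B_{R/4}$ is at most
$\|f_t-\mu\|_{L^1}+Ce^{-cR^2}$. Adding all the contributions, we obtain
\[
\frac d{dt}\int f_t\Phi\ge
-C\Big[R^\kappa+R^\gamma(P+P^{|\gamma|})\,\|f_t-\mu\|_{L^1}\Big]\int f_t\Phi .
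\]
Since $-2<\gamma<0$ and $\beta\le2$, we have
$R^\gamma(P+P^{|\gamma|})=o(R^\beta)$. Also $\Phi=1$ outside $B_R$. Hence
\[
\int f_t\Phi\,dv\ge\exp\big(-a'R^\beta-CtR^\kappa-o(R^\beta)\big),
\]
where the $o(R^\beta)$ is uniform in $t$. Choose $R=C_2t^{1/(\beta-\kappa)}$,
with $C_2$ so large that $CtR^\kappa\le(a''-a')R^\beta/2$. Together
with~\eqref{eq:muPhi}, this gives for large $t$
\[
\|f_t-\mu\|_{L^1}\ge\int(f_t-\mu)\Phi\,dv\ge e^{-a''R^\beta}
=\exp\big(-a''C_2^\beta\,t^{\beta/(\beta-\kappa)}\big).
\]
The third point follows. \qed

\section{Proof of Theorem~\ref{th:cerc}}\label{sec:cerc}

\subsection{The inequalities}
Both estimates come from the following one, which needs no tail assumption.

\begin{proposition}\label{pr:master}
Let $f\in\cF(H_0)$, $D=D(f)\in(0,\infty)$ and $L=\log(e+1/D)$. For every
$R\ge\sqrt L$,
\[
H(f)\le C\,\Theta\,D+C\int_{|v|>R}|v|^2f\,dv,\qquad
\Theta=1+\frac{R^{2-\gamma-\alpha}}{L^{1-\alpha/2}},
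\]
where $C$ depends only on $B$ and $H_0$.
\end{proposition}

\begin{proof}
Since $H\le H_0$, we may assume $D\le\delta_0$. Let $M$ be given by
Proposition~\ref{pr:coer}. Multiplying $R$ by a constant, we may assume that
$\int_{|v|>R}M\le D$. Since $f$ and $\mu$ have the same mass, momentum and
energy,
\[
H(f)\le H(f)+\int h(\mu|M)\,dv=\int h(f|M)\,dv .
\]
By~\eqref{eq:Omega}, the set $\Omega$ contributes at most $CD$ to the last
integral. We now work outside $\Omega$, where $X:=\log(f/M)\le C\jb v^2$.

For $|v|>R$ we use $h(f|M)\le C|v|^2f+M$. For $|v|\le R$ and $f\le2M$ we have
\[
h(f|M)\le C(\sqrt f-\sqrt M)^2\le C\Theta\,\omega\,(\sqrt f-\sqrt M)^2,
\]
because $L^{1-\alpha/2}\le R^2$. So~\eqref{eq:hell} applies.

For $|v|\le R$ and $f>2M$ we have $h(f|M)\le Xf$, and $\ell$ is comparable to
$\min(X,L)$. By~\eqref{eq:gain}, it suffices to show that
\[
X\le C\Theta\,\omega\,\min(X,L)^{1-\alpha/2}.
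\]
If $X\ge L$, this follows from $X\le C\jb v^2$. If $X\le L$, we must show
$X^{\alpha/2}\le C\Theta\omega$. When $\jb v^2\ge L$, we have
\[
X^{\alpha/2}/\omega\le L^{\alpha/2-1}\jb v^{2-\gamma-\alpha}\le C\Theta .
\]
When $\jb v^2\le L$, we have
$X^{\alpha/2}/\omega\le C\jb v^{-\gamma}\le C(1+L^{-\gamma/2})$, and
$L^{-\gamma/2}\le\Theta$ because $R\ge\sqrt L$.
\end{proof}

To prove~\eqref{eq:cercexp} and~\eqref{eq:cercpol}, we may assume that $D$ is
small. Under the exponential moment bound, take $R=CL^{1/\beta}$. The tail
integral is then at most $CD$, and so $H\le CDL^\nu$. Under the polynomial
moment bound, the tail integral is at most $ER^{2-k}$. Taking
$R^{k-\gamma-\alpha}=L^{1-\alpha/2}/D$, we get
\[
H\le C\big(D/L^{1-\alpha/2}\big)^{\frac{k-2}{k-\gamma-\alpha}}.
\]
Inverting these two increasing functions of $D$ near $0$
gives~\eqref{eq:cercexp} and~\eqref{eq:cercpol}.

\subsection{Optimality}
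In the spirit of~\cite{BC}, we give a Maxwellian a low and wide plateau. For
$R\to\infty$, let $G(v)=e^{-U(|v|^2)}$, where
\[
U(x)=\min\Big\{\frac x2,\ L+A\big((x/R^2)^{\beta/2}-1\big)_+\Big\}.
\]
In the exponential case we take $L=A=a'R^\beta$ with $a'>a$. If $\beta=2$ we
also require $a'<1/2$; this is possible because the moment of $\mu$ is finite.
In the polynomial case we take $\beta=2$, $A=1$ and $L=(k+3)\log R+L_0$, with
$L_0$ a large constant.

For large $R$, the function $U$ is nondecreasing and $1$-Lipschitz, and
$U(2x)\le2U(x)$. It equals $x/2$ on $[0,2L]$ and $L$ on $[2L,R^2]$. Put
$\epsilon=e^{-L}R^3$. Then $\epsilon R^2\to0$, $G\le C\jb v^{-5}$, and
\begin{equation}\label{eq:plateau}
\int_{|v|^2\ge2L}G\,|v|^j\,\frac UL\,dv\le C_j\,\epsilon R^j\qquad(j>-3).
\end{equation}

Let $f_R$ be obtained from $G$ by normalizing its mass and temperature. The
amplitude factor tends to $(2\pi)^{-3/2}$ and the dilation factor tends to $1$,
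so $H(f_R)\to0$. The exponential moment of $f_R$ tends to that of $\mu$. In the
polynomial case, the $k$-th moment exceeds that of $\mu$ by at most
$Ce^{-L_0}+o(1)$. Hence $f_R$ belongs to the prescribed class for large $R$.

For a suitable $q<1$, we have $\log(f_R/\mu)\ge cR^2$ on a shell comparable to
$\{qR\le|v|\le R\}$. Since $h\ge0$, it follows that
\begin{equation}\label{eq:Hlow}
H(f_R)\ge c\,\epsilon R^2 .
\end{equation}

To estimate $D(G)$, set
\[
\delta=\log\frac{GG_*}{G'G'_*}=U(x')+U(x'_*)-U(x)-U(x_*).
\]
By the symmetries of the collision integral,
\[
D(G)\le\int_{|v_*|\le|v|,\ \delta>0}B\,GG_*\min(\delta,\delta^2)\,
dv\,dv_*\,d\sigma .
\]
On this domain we have $x>2L$. Indeed, otherwise
$U(x)+U(x_*)=(x+x_*)/2\ge U(x')+U(x'_*)$. Moreover
$\delta\le2U(2x)\le4U(x)$. By~\eqref{eq:xprime},
\[
\delta\le2|x'-x|\le C(w+w^2),\qquad w=\theta\,|v|\,\jb{v_*}.
\]
Hence $\min(\delta,\delta^2)\le C\min(w^2,U(x))$. The integral of this quantity
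against $b\,d\sigma$ is at most $C|v|^\alpha\jb{v_*}^\alpha U(x)^{1-\alpha/2}$.

Next, for $|v|\ge1$,
\[
\int_{|v_*|\le|v|}G_*\jb{v_*}^\alpha|z|^\gamma\,dv_*\le C|v|^\gamma .
\]
This follows from the energy bound on $\{|z|\ge|v|/2\}$, and from
$G\le C\jb v^{-5}$ on its complement. Using~\eqref{eq:plateau}, we conclude
that
\begin{equation}\label{eq:Dup}
D(f_R)\le C\,\epsilon\,R^{\gamma+\alpha}L^{1-\alpha/2}.
\end{equation}

In the exponential case with $\nu>0$, \eqref{eq:Hlow} and~\eqref{eq:Dup} give
$D\le CHL^{-\nu}$ and $\log(1/H)\le CL$. This is the reverse
of~\eqref{eq:cercexp}. In the polynomial case they give $H\ge cR^{2-k}$ and
$D\le CR^{\gamma+\alpha-k}(\log R)^{1-\alpha/2}$. This yields the reverse
of~\eqref{eq:cercpol}. Finally, $\nu=0$ is equivalent to $\beta\ge\beta_*$,
which completes the proof of Theorem~\ref{th:cerc}. \qed

\end{document}
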